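\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{defn}{Definition}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\TR}{\overline{TR}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Frac}{Frac}
\begin{document}
\title{Rationality and Finite Bases for Trace Identities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
Berele proved in \cite{B} that the trace rings of the supermatrix algebras $M_{k,\ell}$ have rational Poincar\'e series, although in general they are not finitely generated. We prove the same, in characteristic zero, for every algebra with trace whose trace codimensions are exponentially bounded. This includes all finite dimensional algebras and superalgebras, with arbitrary traces. We also solve Specht's problem for this class: the trace identities of each such algebra have a finite basis.
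\end{abstract}

\section{Two Problems on Trace Identities}

Our subject is the generic trace rings of an algebra with trace. They can be described by generic elements or by characters of the symmetric groups, and we begin with the latter.

Let $F$ be a field of characteristic zero. The free trace algebra is $F\langle x_1,x_2,\ldots\rangle$ with central indeterminates $\tr(w)$ adjoined, one for each non-empty word $w$ up to rotation. A \emph{trace T-ideal} is an ideal $\Gamma$ which is closed under substituting polynomials without constant term for the variables, and under $\tr$ wherever $\tr$ is defined. The trace identities of an algebra with trace form such an ideal. If the algebra has a unit, we regard $\tr(1)$ as a given scalar.

Let $V_r(\Gamma)$ be the $S_r$-module of multilinear trace polynomials of degree $r$ modulo $\Gamma$. Its dimension $c_r(\Gamma)$ is the \emph{trace codimension}. Let $\bar m_\lambda$ be the multiplicity of the irreducible indexed by $\lambda$ in $V_r(\Gamma)$, and let $m_\lambda$ be its multiplicity in the span of the pure trace polynomials. The Poincar\'e series of $\Gamma$ are
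$$P(\Gamma;n,m)=\sum m_\lambda HS_\lambda(t_1,\ldots,t_n;u_1,\ldots,u_m)$$
and the corresponding sum $\bar P(\Gamma;n,m)$ with $\bar m_\lambda$. Here $HS_\lambda$ is the hook Schur function. These are the Poincar\'e series of the pure and mixed trace rings of $n$ even and $m$ odd generic elements. A rational function is \emph{nice} if it has a denominator which is a product of terms $1-w$, with each $w$ a monic monomial.

For ordinary polynomial identities there are two basic finiteness theorems. Kemer \cite{K} proved that every T-ideal is finitely generated, solving Specht's problem, and Belov \cite{Be} proved that relatively free algebras have rational Poincar\'e series. For trace identities the two questions have been answered for particular algebras. Finite bases were found by Procesi and Razmyslov for matrices (see \cite{AGPR}), by Razmyslov \cite{Ra} for $M_{k,\ell}$, and for various small algebras, as in \cite{IKL}. Rationality is automatic when the trace ring is finitely generated, but this already fails for $M_{1,1}$, and for $F\oplus F$ with $\tr(a,b)=a-b$. Berele \cite{B} obtained rationality for $M_{k,\ell}$ from an integral formula conjectured by Budzik. His proof uses an expression for $m_\lambda$ in terms of Kronecker coefficients, which is special to $M_{k,\ell}$. Our main result needs no such formula.

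\begin{thm}\label{main}
Let $\Gamma$ be a trace T-ideal with $c_r(\Gamma)\le C^r$ for some $C\ge1$ and all $r$.
\begin{enumerate}
\item[(a)] $P(\Gamma;n,m)$ and $\bar P(\Gamma;n,m)$ are nice rational functions for all $n,m$.
\item[(b)] $\Gamma$ is finitely generated as a trace T-ideal.
\end{enumerate}
\end{thm}

A multilinear function is determined by its values on a basis. So the hypothesis holds for every finite dimensional algebra with trace, and for the Grassmann envelope of every finite dimensional superalgebra with an even supertrace. It passes to larger T-ideals, so all subvarieties are covered too. By Regev's codimension bound it also holds for every p.i.\ algebra with zero trace. Thus the theorems of Kemer and Belov in characteristic zero are special cases; we use neither. Part (a) is false without a growth hypothesis, see Section~\ref{examples}.

The plan of the proof is as follows. We filter the trace ring by subquotients of finite modules over larger, noetherian rings. We then show that a subquotient stable under substitutions agrees with a finite module, or with a space of exact differential forms, up to an error with smaller support.

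Several ideas come from earlier work. Absorbing traces into alternating polynomials is due to Razmyslov and Zubrilin, see \cite{AGPR}. Inductions based on absorption underlie \cite{K,Be} and the work on T-spaces in \cite{G,Sh,BCM}. In commuting variables, and with a fixed number of tensor factors, noetherianity and rationality were proved by Sam, Snowden and Tosteson \cite{SST} and by Feigin, Kanel-Belov and Khoroshkin \cite{FKK}. The latter paper also uses induction on supports and meets the de Rham differential. Here the variables do not commute, and the number of traces in a product is unbounded.

\section{Properties of Generic Matrices and Vector Fields}

Extension of scalars does not affect Theorem~\ref{main}, so we take $F$ algebraically closed. We fix a finite set $X$ of variables, at least three of them even and at least two odd. Let $A=F\langle X\rangle$, and let $A^+$ be the ideal generated by $X$. Until Section~\ref{final}, parity is only a grading and introduces no signs.

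Let $G_r$ be the algebra of generic $r\times r$ matrices indexed by $X$, let $C_r$ be its pure trace ring, and let $\bar C_r=C_rG_r$. For $a\in A$ let $p_a$ be the characteristic polynomial, with coefficients in $C_r$. For the next two theorems see \cite{AGPR}, and also \cite{V} for \ref{generic}(c).

\begin{thm}[Procesi, Razmyslov, Vaccarino]\label{generic}\
\begin{enumerate}
\item[(a)] $C_r$ is finitely generated. The quotient of $C_r\otimes A$ by the ideal generated by all $p_a(a)$ is a finite $C_r$-module, and hence so is $\bar C_r$.
\item[(b)] Homomorphisms from $C_r$ to an algebraically closed field correspond to semisimple $r$-dimensional representations of $A$ over that field.
\item[(c)] A multiplicative polynomial law, homogeneous of degree $r$, from $A$ to a commutative algebra $R$ is the determinant followed by a homomorphism $C_r\to R$.
\item[(d)] There is a multilinear central polynomial $f(y_1,\ldots,y_{r^2};z)$ for $r\times r$ matrices such that $\sum_if(\ldots,ay_i,\ldots;z)=r\tr(a)f$.
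\end{enumerate}
\end{thm}

\begin{thm}[Razmyslov, Kemer, Braun, Lewin]\label{RKB}
A finitely generated p.i.\ algebra has nilpotent nilradical. It satisfies all identities of some $M_r(F)$, and in particular a Capelli identity.
\end{thm}

We will also need these results from \cite{BR} and \cite{Ru}.

\begin{thm}[Berele and Regev]\label{hook}
$HS_\lambda(t_1,\ldots,t_n;u_1,\ldots,u_m)\ne0$ if and only if $\lambda_{n+1}\le m$.
\end{thm}

\begin{thm}[Rudakov]\label{rud}
Consider the Lie algebra of polynomial vector fields in $d\ge2$ variables, and let $T$ be the span of the constant fields. Let $S(T)\otimes U$ be the module induced from a finite dimensional simple $\mathfrak{gl}_d$-module $U$. Suppose that a non-zero element of $S^\kappa(T)\otimes U$, $\kappa>0$, is killed by all fields with homogeneous quadratic coefficients. Then $\kappa=1$, and the element generates a $\mathfrak{gl}_d$-module isomorphic to some $\Lambda^pT$.
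\end{thm}

This is the dual form of the fact that the exterior derivative is the only natural linear operator of positive order between irreducible tensor fields.

We use the following facts in characteristic zero without comment. Derivations preserve the minimal primes of a commutative noetherian ring, and the radical of a finite dimensional algebra. Finite dimensional semisimple modules over a Lie algebra remain semisimple under tensor products and under restriction to ideals. Derivations and differential operators extend uniquely to localizations and to algebraic field extensions.

\section{Coherent Modules}

Let $\g$ be the Lie algebra of parity preserving derivations $A\to A^+$. It is spanned by the derivations $q\partial_x$, which send $x$ to $q$ and the other variables to zero. The words \emph{stable} and \emph{equivariant} refer to $\g$. In a multigraded module we always require $x\partial_x$ to act as the degree in $x$. If $R$ is commutative and $I\subseteq R\otimes A^+$ is an ideal graded by parity, $\g(I)$ denotes the set of elements of $R\otimes\g$ with values in $I$.

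\begin{defn}
A \emph{frame} is a finitely generated, connected, $\mathbb N^X$-graded commutative algebra $R$ on which $\g$ acts by derivations, together with equivariant linear maps $\tau,\chi:A\to R$ which vanish on odd elements and satisfy the following.
\begin{enumerate}
\item $\chi$ is a \emph{character}, that is, the trace followed by a homomorphism $C_r\to R$. We let $\mathcal H\subseteq R\otimes A^+$ be the ideal generated by the $a\,p_a(a)$, $a\in A^+$.
\item The $R$-linear extension of $\tau$ vanishes on a power of $\mathcal H$.
\item $R$ is a finite module over $F[\tau(A),\chi(A)]$.
\end{enumerate}
A \emph{coherent module} is a finite $\mathbb Z^X$-graded $R$-module, with a compatible action of $\g$, which is killed by $\g(\mathcal H^N)$ for some $N$.
\end{defn}

In the application $\tau$ is the given trace, and $\chi$ is an auxiliary trace by which we are not allowed to multiply. Accordingly, a \emph{$\tau$-submodule} is a stable subspace closed under multiplication by $\tau(A)$. We call a module \emph{good} if its $\tau$-submodules satisfy the ascending chain condition and all have nice rational Poincar\'e series, allowing Laurent numerators. Goodness passes to $\tau$-submodules, quotients and extensions. Most of the paper is the proof of the following.

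\begin{thm}\label{coh}
Every coherent module is good.
\end{thm}

We first describe a frame $R$ which is a domain. Let $K$ be the algebraic closure of $\Frac R$, let $A_K=K\otimes A$, and call $M_K=K\otimes_RM$ the \emph{fibre} of $M$. The action of $\g$ extends to $K$ and to $M_K$. Let $J$ be the intersection of $A_K^+$ with the kernel of the semisimple representation with character $\chi$. Then $\mathcal H\subseteq J$. For $a\in J$ we have $a\,p_a(a)=a^{r+1}$, so by the Nagata--Higman theorem $K\mathcal H$ contains a power of $J$. Hence a finite torsion-free graded module with compatible action is coherent if and only if $\g(J^N)$ kills its fibre for some $N$. From now on $N$ is taken sufficiently large for the finitely many modules under discussion.

The right $A_K$-module $A_K/\{a:\tau(aA)=0\}$ has finite dimension, say $\rho$. Let $\chi_0$ be its character and put $B=F[\tau(A),\chi_0(A)]\subseteq K$. The $\rho\times\rho$ minors $\Delta(a;b)=\det(\tau(a_ib_l))$, with $a_i,b_l\in A$, are not all zero, and
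$$\chi_0(y)\Delta(a;b)=\sum_i\Delta(a_1,\ldots,a_iy,\ldots,a_\rho;b).$$
So there is an element $\Delta\ne0$ with
\begin{equation}\label{cond}\Delta B\subseteq F[\tau(A)].\end{equation}

Write $S=A_K/J=S_0\times S_1\times\cdots\times S_j$. Here $S_0$ is the product of $A_K/A_K^+$ and the other graded simple factors occurring in $\chi_0$, and $S_1,\ldots,S_j$ are the remaining graded simple factors. Let $P_i$ be the kernel of $A_K\to S_i$. For $i\ge1$ put
$$I_i=\Big(\bigcap_{l\ne i}P_l\Big)^N,\qquad \g_i=\g(I_i).$$
The ideal $I_i$ maps onto $S_i$. Since $\tau$ vanishes on $P_0^N$, the elements of $\g_i$ kill $B$.

For $i\ge1$, $S_i$ is a matrix algebra with a block grading, or a product of two matrix algebras interchanged by the parity automorphism. Fix a form of it over $F$. Let $Y_i$ be the affine space of parity preserving maps from $X$ to this form, so that $A_K\to S_i$ is a point $y_i\in Y_i(K)$. The even units form a connected reductive group acting on $Y_i$ by conjugation. Let $R_i$ be the ring of invariants; it is generated by sums of eigenvalues of words \cite{LP}. Let $\chi_i:A\to R_i$ be the sum of an irreducible character of $S_i$ and its parity twist. Then $R_i$ is finite over $F[\chi_i(A)]$.

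Let $\Omega_i^p$ be the space of polynomial $p$-forms on $Y_i$ which are invariant and horizontal. It is a finite $R_i$-module. Generically it is the module of $p$-forms on $\operatorname{Spec}R_i$, because the quotient map is generically a principal bundle. The algebra $\g$ acts on $Y_i$ by invariant vector fields, and so on $\Omega_i^p$ by Lie derivatives and by contractions. Let $Z_i^p\subseteq\Omega^p_i$ be the closed forms. Contraction with the Euler field shows that $Z_i^0=F$ and $Z_i^{p+1}=d\Omega_i^p$.

\begin{lem}\label{product}
Evaluation at $y_1,\ldots,y_j$ embeds $R^*=B\otimes R_1\otimes\cdots\otimes R_j$ equivariantly in $K$. With $\tau$ and the character $\chi_0+\cdots+\chi_j$, it is a frame having the same $K$ and $J$ as $R$. Every torsion-free coherent $R$-module is a $\tau$-submodule of a torsion-free coherent $R^*$-module.
\end{lem}
\begin{proof}
Let $\psi$ be the character of a graded simple factor of $S$, with kernel $P$, and let $v\in\g$. The $K$-linear extension of $a\mapsto v(\psi(a))-\psi(va)$ vanishes on $P^2$. The ideals $P^2$ are pairwise comaximal and $\chi$ is equivariant, so each $\psi$ is equivariant. Hence the map $B\otimes\bigotimes_iF[\chi_i(A)]\to K$ is equivariant.

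Regard the elements of its kernel as polynomial functions on $\prod Y_i$ with coefficients in $B\subseteq K$. They vanish at $(y_1,\ldots,y_j)$. Their $K$-span is preserved by $\g_1+\cdots+\g_j$, and these vector fields span the tangent space at that point. So the kernel is zero. The domain $R^*$ is integral over this ring, so it too embeds equivariantly.

The eigenvalues in $S$ of elements of $A$ are integral over both $F[\chi(A)]$ and $F[(\chi_0+\cdots+\chi_j)(A)]$. Thus $RR^*$ is a finitely generated algebra which is finite over $R^*$. By the Artin--Tate lemma $R^*$ is finitely generated, and the conditions for a frame follow. For the last statement use $M\subseteq R^*M\subseteq M_K$.
\end{proof}

We call a frame \emph{standard} if it has the form $R^*$. Omitting a factor $R_i$ from it gives another standard frame $R'$. Note that $\bigcap_{l\ne i}P_l$ is the intersection of $A_K^+$ with the kernel of the form $\sum_{l\ne i}\chi_l(ab)$. Therefore $\g_i$ is defined over $\Frac R'$ and is normalized by $\g$.

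\section{The Isotropy Algebra}

In this section $R$ is standard. We give $K\otimes\g$ the $K$-bilinear bracket. It acts on $K\otimes_FM$, and we call the image in $M_K$ of an element of $K\otimes_FM$ its \emph{value}. Since $[K\otimes\g,\g(J^{N+1})]\subseteq\g(J^N)$, for fixed $s$ and large $N$,
\begin{equation}\label{cont}
v_1\cdots v_sm\mbox{ has value zero if some $v_a$ lies in }\g(J^N).
\end{equation}
So we may compute with derivations of the $J$-adic completion $\hat A$. Because $A_K$ is free, $\hat A$ is the completed tensor algebra over $S$ of $V=J/J^2$, compatibly with parity; see \cite{CQ}.

Fix $i\ge1$ and let $e_i$ be the unit of $S_i$. Let $\hat I_i$ be the closed ideal generated by $e_i$, and let $\hat\g_i$ consist of the even continuous derivations with values in $\hat I_i$. It is an ideal in the Lie algebra of even continuous derivations, and it agrees with $\g_i$ modulo $J^N$. Each of its elements has the form $\ad c+\theta$, where $c\in\hat I_i$ and $\theta$ is an $S$-linear derivation, given by a bimodule map $V\to\hat I_i$.

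Split off the copies of the graded bimodule $S_i$ in $V$:
$$V=S_i\xi_1\oplus\cdots\oplus S_i\xi_{d_i}\oplus V',$$
where the $\xi_a$ are even and commute with $S$. Write $f\partial_a$ for the $S$-linear derivation which sends $\xi_a$ to $f$ and kills $V'$ and the other $\xi_b$, and put $\partial_a=e_i\partial_a$.

Let $T_i$ be the space of derivations of $K$ which kill $B$ and all $R_l$ with $l\ne i$. By generic smoothness of $Y_i\to\operatorname{Spec}R_i$, the map $\hat\g_i\to T_i$ is onto. Let $\kk_i$ be its kernel. Inner derivations, and the $\theta$ with values in $\hat J$, lie in $\kk_i$, while $\chi_i(\partial_a\xi_b)=\delta_{ab}\chi_i(1)$. So the $\partial_a$ form a basis of $T_i$, and $d_i=\dim R_i\ge3$.

We have
$$\hat\g_i=\sum_aK\langle\langle\xi\rangle\rangle\partial_a+\mathfrak h_i,$$
where $\mathfrak h_i$ consists of those $\ad c+\theta$ for which every $\theta(\xi_a)$ lies in the ideal generated by $V'$. Note that $[\partial_a,\mathfrak h_i]\subseteq\mathfrak h_i\subseteq\kk_i$. Thus $\kk_i$ acts on $T_i=\hat\g_i/\kk_i$ through the copy of $\mathfrak{gl}_{d_i}$ spanned by the $\xi_a\partial_b$. We call the $\kk_i$-modules $\Lambda^pT_i^*$, $0\le p\le d_i$, \emph{exceptional}. They include the trivial module.

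The \emph{isotropy algebra} $\kk=\sum_i\kk_i$ acts linearly on fibres. By \emph{weight} we mean eigenvalue of $\ad\eta$, where $\eta=\sum\xi_a\partial_a$. Elements of $\kk$ of non-zero weight lie in the ideal of elements which strictly raise the $\hat J$-adic filtration. On a semisimple fibre this ideal has nilpotent, and so central, image. It follows that
\begin{equation}\label{wt}
\mbox{elements of $\kk$ of non-zero weight kill every semisimple fibre.}
\end{equation}
In particular $\eta$ acts centrally on such a fibre, which is therefore semisimple over $\mathfrak{gl}_{d_i}$.

Call a torsion-free coherent module $M$ \emph{generically simple} if $\Frac R\otimes_RM$ has no proper non-zero stable subspace over $\Frac R$.

\begin{lem}\label{ss}
If $M$ is generically simple, then $M_K$ is semisimple over $\kk$. Over each $\kk_i$, it is either a multiple of one exceptional module or has no exceptional constituent.
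\end{lem}
\begin{proof}
The elements of $\Frac R\otimes\g$ which kill $R$ generate an associative algebra of linear operators on $\Frac R\otimes_RM$. This algebra is normalized by $\g$, and hence so is its radical. The radical times the module is a proper stable subspace, so the radical is zero. After extending scalars to $K$, the images of $\kk$ and $\kk_i$ are ideals in a Lie algebra acting semisimply, so they act semisimply. Finally, the image of the evaluation map $\operatorname{Hom}_{\kk_i}(\Lambda^pT_i^*,M_K)\otimes\Lambda^pT_i^*\to M_K$ is stable and defined over $\Frac R$. So it is zero or everything.
\end{proof}

Let $R^\circ=B[\chi(A)]$ and $K^\circ=\Frac R^\circ$. Then $R^\circ$ is a frame, and $R$ is finite over it. By a \emph{bundle} we mean a finite dimensional $K^\circ$-space $Q$ with a compatible action of $\g$, whose fibre $Q_K=K\otimes_{K^\circ}Q$ is killed by $\g(J^N)$ and is semisimple over $\kk$. Put $T=\bigoplus_iT_i$.

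\begin{lem}\label{symbol}
Let $\delta:W\to Q$ be an equivariant $B$-linear differential operator of order at most $\kappa$ between bundles, with transposed symbol $\sigma:Q_K^*\to S^\kappa(T)\otimes W_K^*$. Let $U\subseteq Q_K^*$ be a $\kk$-submodule whose dual has no exceptional constituent over $\kk_i$. Then $\sigma(U)$ has degree zero in $T_i$.
\end{lem}
\begin{proof}
For $f\in Q_K^*$ regard $f\delta$ as a functional on $K\otimes_FW$. The derivations $\partial_a$, taken for all $j$ factors, commute and form a basis of $T$. So we may write uniquely
$$f\delta=\sum_{|\alpha|\le\kappa}\partial^\alpha w_\alpha,\qquad w_\alpha\in W_K^*.$$
Up to sign, the top terms form $\sigma(f)$. The map $f\mapsto f\delta$ commutes with $\kk$.

Let $h\in\kk_i$ have weight one. By (\ref{wt}), $h$ kills $f$, and so it kills $f\delta$. Move $h$ to the right in $\sum h\partial^\alpha w_\alpha$ and collect the terms of order $\kappa-1$. Both $h$ and its commutator with a $\partial$ of another factor lie in $\kk$ and have weight one, so they kill $W_K^*$. Hence only the terms with $|\alpha|=\kappa$ contribute, through single and double commutators with the $\partial_a$ of factor $i$.

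Taking $h=\xi_a\xi_b\partial_c$ shows that $\sigma(f)$ is killed by the quadratic fields in a sum of induced modules $S(T_i)\otimes W_K^*$. By Theorem~\ref{rud}, its part of positive degree in $T_i$ has the form $\sum_a\partial_aw_a$, and generates a sum of exterior powers of $T_i$ over $\mathfrak{gl}_{d_i}$. Here we treat the $\partial$'s of the other factors as constants.

We claim that $\mathfrak h_i$ kills each $w_a$. By (\ref{wt}) it is enough to consider $\gamma=\ad c+\theta$ of weight zero. The ideal $\hat I_i$ is the product of the spaces $e_{l_0}Ve_{l_1}\cdots Ve_{l_s}$ in which some index equals $i$. Let $\mu_b$ insert $\xi_b$ at the first such index, so that $\partial_a\mu_b-\mu_b\partial_a=\delta_{ab}$. Let $h=\ad(\mu_bc)+\mu_b\theta$, the second term being defined by its restriction to $V$. Then $h\in\mathfrak h_i$ has weight one, and
$$[\partial_a,h]=\delta_{ab}\gamma+\sum_s\xi_bq_s\partial_s,\qquad q_s=\partial_a\theta(\xi_s).$$
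The $q_s$ lie in the ideal generated by $V'$ and involve no $\xi$. For $b'\ne b$ we have $\xi_bq_s\partial_s=[q_s\partial_{b'},\xi_b\xi_{b'}\partial_s]$, which acts as zero by (\ref{wt}). The double commutators of $h$ lie in $\mathfrak h_i$ and have weight $-1$, so they also act as zero. Our relation therefore reads $0=\sum_a[\partial_a,h]w_a=\gamma w_b$, as claimed.

Thus $f\mapsto\sum\partial_aw_a$ is a $\kk_i$-map from $U$ into a sum of duals of exceptional modules. So it is zero.
\end{proof}

In the exceptional case the factor $R_i$ splits off.

\begin{lem}\label{split}
Let $M$ be torsion-free and coherent, with $M_K$ a multiple of $\Lambda^pT_i^*$ over $\kk_i$. Write $R=R_i\otimes R'$. Then there is a torsion-free coherent $R'$-module $M'$ such that $M$ embeds equivariantly in $\Omega_i^p\otimes M'$ as an $R$-submodule of full rank.
\end{lem}
\begin{proof}
Let $K'=\Frac R'$ and let $\mathfrak l$ be the $K'$-form of $\g_i$. It acts $K'$-linearly on $K'\otimes_{R'}M$ and on $K'\otimes\Omega_i^p$. Let $\Phi$ be the space of $K'\otimes R_i$-linear maps from the first to the second which commute with $\mathfrak l$. We claim that passing to fibres gives
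\begin{equation}\label{phi}
K\otimes_{K'}\Phi\cong\operatorname{Hom}_{\kk_i}(M_K,\Lambda^pT_i^*).
\end{equation}

The formation of $\Phi$ commutes with extension of $K'$ to $K$. Make this extension, and complete at the point $K\otimes R_i\to K$. The point is smooth, both modules are free there, and $\g_i$ spans the tangent space. By the Poincar\'e--Birkhoff--Witt theorem, the completed module of homomorphisms is coinduced from its fibre. So every element on the right of (\ref{phi}) extends uniquely to a homomorphism $\phi$ of the completions commuting with $\g_i$. For $m\in M$, pull $\phi(m)$ back to a formal form $\omega$ on $Y_i$ at $y_i$. It is horizontal and infinitesimally invariant. So (\ref{phi}) will follow once we show that $\omega$ is a polynomial form.

Fix $x\in X$ and let $A'=K\langle X\setminus\{x\}\rangle$. Two even elements and one odd element suffice to generate $S_i$. Hence some discriminant $\det(\chi_i(w_aw_b))$ of $\dim S_i$ words in $A'$ is a non-zero element of $R_i$, and so $A'$ maps onto $S_i$. Moreover $A'\cap I_i$ maps onto $S_i$. Otherwise $S_i$ would be a quotient of the image of $A'$ in $\prod_{l\ne i}S_l$, and then $\chi_i(x')$ would be algebraic over $R'$ for an even $x'\ne x$, contrary to Lemma~\ref{product}.

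Consider the fields $q\partial_x\in\g_i$ with $q\in A'$. They lower the degree in $x$, so all sufficiently long products of them kill $m$, and hence kill $\omega$. On $Y_i$ they point along the coordinates of $x$, they span these directions at $y_i$, and their coefficients do not involve these coordinates. So a formal function killed by all products of a given length is a polynomial in the coordinates of $x$. Apply this to the coefficients of the terms of $\omega$ having the most differentials of those coordinates. These terms are then themselves killed by long products, so we may subtract them and repeat. Thus $\omega$ has bounded degree in each $x$, which proves (\ref{phi}).

Since $\g$ normalizes $\mathfrak l$, it acts on $\Phi$ by commutators. By (\ref{phi}), the equivariant map $M\to\Omega_i^p\otimes\Phi^*$ is an isomorphism on fibres. Let $M'\subseteq\Phi^*$ be the smallest $F$-subspace with $M\subseteq\Omega_i^p\otimes M'$. It is stable and graded. It is also an $R'$-module, generated by the coefficients of finitely many generators of $M$. It is coherent because $\mathfrak l$ kills $\Phi^*$.
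\end{proof}

\section{Absorbing the Character}

We now show how substitutions produce differential operators. The frame $R$ is still standard. Put
$$\cP=B\otimes A^{\otimes j},\qquad \cE=(A_K/J^N)^{\otimes_Kj}.$$
The image of $\cP$ spans the finite dimensional $K$-algebra $\cE$. For a permutation $\pi$ let $I_\pi$ be the image of $I_{\pi(1)}\otimes\cdots\otimes I_{\pi(j)}$ in $\cE$. Let $\mathfrak f\subseteq\cP$ be the preimage of $\sum_\pi I_\pi$.

\begin{lem}\label{absorb}
Let $Q$ be a bundle, and let $\lambda:\cP\to Q$ be a map which extends to a $K$-linear map $\cE\to Q_K$ with $\lambda(I_{\rm id})\ne0$. Then there are a non-zero $B$-linear differential operator $\delta:K^\circ\to Q$ and a non-zero ideal $\mathfrak c\subseteq R^\circ$ such that $\delta(\mathfrak c)\subseteq\lambda(\mathfrak f)$.

Moreover, $\delta$ has the following property. Let $f\in Q_K^*$ and $i$ be such that $f\lambda$ vanishes on every $I_\pi$ once the factor $I_i$ is replaced by $I_i\cap J$. Then the extension of $f\delta$ to $K$ is $R_i$-linear.
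\end{lem}
\begin{proof}
Let $\bar A_i$ be the image of $A$ in $S_i$. By Lemma~\ref{product}, all simple modules of $S_1\otimes\cdots\otimes S_j$ have the same annihilator $\mathfrak p$ in $\cP$, and
$$\cP/\mathfrak p=B\otimes\bar A_1\otimes\cdots\otimes\bar A_j.$$
Indeed, the annihilator is the kernel of the trace form, and here that form is a tensor product of forms. This prime p.i.\ algebra has Krull dimension $\dim B+\sum d_i$.

A simple $\cE$-module is a tensor product of $j$ simple $S$-modules. Its annihilator in $\cP$ is prime, and the quotient has dimension at most $\dim B$ plus the sum of the $d_i$ over the distinct $i\ge1$ which occur. So if the annihilator is contained in $\mathfrak p$, then it equals $\mathfrak p$, and the factors come from $S_{\pi(1)},\ldots,S_{\pi(j)}$ for some permutation $\pi$. We call such a module \emph{full}.

A non-zero ideal of a prime p.i.\ ring meets the center. So some element of $\cP$ acts as a non-zero scalar on each full module and as zero on the other simple modules. A high power $w$ of it maps to a unit of $\epsilon\cE\epsilon$, where $\epsilon$ is an idempotent. Comparing simple modules gives
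$$I_{\rm id}\subseteq\cE\epsilon\cE\subseteq\textstyle\sum_\pi I_\pi.$$
Let $\mathfrak r\subseteq\cP$ be the preimage of the radical of $\epsilon\cE\epsilon$, so that $w\mathfrak pw\subseteq\mathfrak r$. Take $s\ge0$ maximal with $\lambda(\cP w\cP w\mathfrak r^s\cP)\ne0$. Choose $\alpha,u,\beta\in\cP$ and $z\in\mathfrak r^s$ such that
$$\mu(a)=\lambda(\alpha wauwz\beta)$$
satisfies $\mu(1)\ne0$. Since $w\cP w$ spans $\epsilon\cE\epsilon$, the maximality of $s$ gives $\mu(\mathfrak p)=0$. Also $\mu(\cP)\subseteq\lambda(\mathfrak f)$, and $\mu(a)=\mu(\epsilon a)$ on $\cE$.

By Theorem~\ref{generic}(d), the center of $\bar A_i$ contains a non-zero ideal of the trace ring of $\bar A_i$. Hence it contains a non-zero ideal $\mathfrak c_i$ of $F[\chi_i(A)]$. So $\cZ=B\otimes\bigotimes_i(F+\mathfrak c_i)$ is both a subring of $R$ and a central subring of $\cP/\mathfrak p$. By integrality, $\cZ\cap R^\circ$ contains a non-zero ideal $\mathfrak c$ of $R^\circ$.

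Decompose $\cE/K\mathfrak p$ according to the homomorphisms $\varphi:\cZ\to K$, with central idempotents $\epsilon_\varphi$. Then $\mu=\sum\mu_\varphi$ on $\cZ$, where $\mu_\varphi(a)=\mu(\epsilon_\varphi a)$. Only central characters of full modules contribute, and these are injective. The map $\mu_\varphi$ kills a power of the kernel of $K\otimes\cZ\to K$, so it is a differential operator on $\varphi(\cZ)$.

If the full module has permutation $\pi$, then by Theorem~\ref{generic}(d) the extension of $\varphi$ to fractions sends $\chi_l(a)$ to $\chi_{\pi(l)}(a)$. Hence $\varphi$ is the identity on $\cZ\cap R^\circ$. So the restriction of $\mu$ to this ring is a non-zero $B$-linear differential operator. We let $\delta$ be its extension to $K^\circ$.

For the last statement, the same formula shows that every simple module of $\cE/K\mathfrak p$ with central character $\varphi$ has its factors in $S_{\pi(1)},\ldots,S_{\pi(j)}$. So $\epsilon_\varphi$ lies in the image of $I_\pi$. Let $\pi(l)=i$ and $c\in\mathfrak c_l$. Then $c-\varphi(c)$ is represented by an element of $P_i$ in position $l$. By hypothesis $f\mu_\varphi$ kills all multiples of $c-\varphi(c)$. Thus $f\mu_\varphi$ is linear over $\varphi(\mathfrak c_l)$, and so over $R_i$, which is algebraic over it. Now sum over $\varphi$.
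\end{proof}

\section{Proof that Coherent Modules Are Good}

Let $R$ be standard and $0\le h\le j$. Let $M'$ be a generically simple coherent module over $B\otimes R_{h+1}\otimes\cdots\otimes R_j$, whose fibre has no exceptional constituent for any of these $j-h$ factors. For $q_1,\ldots,q_h\ge1$ put
$$L=\Omega_1^{q_1-1}\otimes\cdots\otimes\Omega_h^{q_h-1}\otimes M',\qquad
Z(q)=Z_1^{q_1}\otimes\cdots\otimes Z_h^{q_h}\otimes M'.$$
Let $d:L\to Z(q)$ be the tensor product of the $h$ exterior derivatives. It is onto.

For $i\le h$, $\kk_i$ acts trivially on the fibre of $M'$. For $i>h$ it acts through the same operators as it does for the smaller frame, by the Chinese remainder theorem. So $L_K$ is semisimple over $\kk$, by Lemma~\ref{ss}.

\begin{lem}\label{key}
Let $U\subseteq Z(q)$ be a $\tau$-submodule, and let $L_0$ be the largest $R^\circ$-submodule of $L$ with $dL_0\subseteq U$. Then $L_0$ is stable. If $L/L_0$ is torsion-free, then $U=dL_0$.
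\end{lem}
\begin{proof}
Stability follows from $r\,vm=v(rm)-v(r)m$. Let $Q=K^\circ\otimes_{R^\circ}(L/L_0)$, and let $\bar U=d^{-1}(U)/L_0\subseteq Q$.

The space $K\otimes_{R^\circ}L$ is the direct sum of the fibres of $L$ along the embeddings $R\to K$ which fix $R^\circ$. Such an embedding extends to an automorphism of $K$, which commutes with $\g$ and permutes $P_1,\ldots,P_j$. For a set $D$ of $h$ indices, let $L^D$ be the sum of the fibres for which this permutation takes $\{1,\ldots,h\}$ to $D$. Over $\kk_i$, all constituents of $L^D$ are exceptional if $i\in D$, and none is if $i\notin D$. So $Q$ is a bundle, and $Q_K=\bigoplus Q^D$, where $Q^D$ is the image of $L^D$. Each $Q^D$ is stable.

Call a $B$-linear differential operator $\delta:K^\circ\to Q$ \emph{admissible} if it maps some non-zero ideal of $R^\circ$ into $\bar U$, and each component $K\to Q^D$ of its extension is $R_i$-linear for all $i\in D$. We first show that every admissible operator is zero.

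Suppose not, and let $\kappa$ be the least order of a non-zero one. Let $W$ be the set of admissible operators of order at most $\kappa$. It is a $K^\circ$-space under composition on the right with multiplications, and $\g$ acts on it by commutators. The symbol embeds $W_K$ in $S^\kappa(T)\otimes Q_K$, so $W$ is a bundle. The map $\delta\mapsto\delta(1)$ is an equivariant $B$-linear differential operator $W\to Q$ of order $\kappa$. On $(Q^D)^*$ its symbol has degree zero in $T_i$, by admissibility if $i\in D$ and by Lemma~\ref{symbol} if $i\notin D$. So $\kappa=0$. Then $\bar U$ contains a non-zero $R^\circ$-module $\mathfrak c\,\delta(1)$, contrary to the choice of $L_0$.

Now fix $m\in U$ and variables $x_1,\ldots,x_j\in X$, not necessarily distinct. Given $a_1,\ldots,a_j\in A$, let $v_s=a_s'\partial_{x_s}$, where $a'_s$ is the component of $a_s$ in $A^+$ having the parity of $x_s$. Define two maps on $\cP$ by
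\begin{align*}
\Lambda(b\otimes a_1\otimes\cdots\otimes a_j)&=\Delta b\,v_1\cdots v_jm,\\
\lambda(b\otimes a_1\otimes\cdots\otimes a_j)&=\Delta b\sum_\psi\iota_1(v_{\psi(1)})\cdots\iota_h(v_{\psi(h)})\prod_{s\notin\operatorname{im}\psi}v_s'\;m.
\end{align*}
Here $\psi$ runs over the injections $\{1,\ldots,h\}\to\{1,\ldots,j\}$, $\iota_l$ is contraction in the $l$-th factor, $v'$ is the action on $M'$ alone, and the product is in increasing order. The map $\lambda$ has values in $L$. By (\ref{cond}), $\Lambda$ has values in $U$.

Expand each $v_s$ in $\Lambda$ as the sum of its actions on the tensor factors. Since $m$ is closed in each of the first $h$ factors, Cartan's formula shows that $d\lambda$ is the sum of those terms in which each of these factors receives exactly one field. By (\ref{cont}), all the terms extend to $\cE$, with values in the fibres over $R^\circ$.

Evaluate them on $I_\pi$, in a fibre belonging to $D$. There each of the first $h$ factors corresponds to some $S_i$, $i\in D$. Apply (\ref{cont}) to each tensor factor separately. A term has value zero unless, for each $i\in D$, the field from $\g_i$ acts on the factor corresponding to $S_i$, and all the other fields act on $M'$. Hence $\Lambda=d\lambda$ on $\mathfrak f$, and $\lambda(\mathfrak f)\subseteq d^{-1}(U)$. Likewise just one term of $\lambda$ survives. It vanishes if, for some $i\in D$, the field from $\g_i$ has values in $J$, since we then contract with a zero tangent vector.

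If the composite $\cP\to L\to Q$ were non-zero on $I_{\rm id}$, Lemma~\ref{absorb} would now give a non-zero admissible operator. So it vanishes on $I_{\rm id}$, for all choices of $x_1,\ldots,x_j$.

Let $\varepsilon=\sum x\partial_x$ and $m_1=\iota_1(\varepsilon)\cdots\iota_h(\varepsilon)m\in L$. Fix $D$. For $i\in D$ choose $v_i\in\g_i$ congruent to $\varepsilon$ modulo $P_i$, and for $i\notin D$ choose any $v_i\in\kk_i$. We find that $\prod_{i\notin D}v_i$ kills the image of $m_1$ in $Q^D$. For $i\notin D$ the algebra $\kk_i$ kills no non-zero vector of $Q^D$, because the trivial module is exceptional. So the image of $m_1$ in every $Q^D$ is zero, and $m_1\in L_0$.

Finally, $dm_1=\varepsilon_1\cdots\varepsilon_hm$, where $\varepsilon_l$ multiplies by the degree in the $l$-th factor. These degrees are positive. So an injective, degree preserving map sends $U$ into $dL_0\subseteq U$. The homogeneous components are finite dimensional, and hence $U=dL_0$.
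\end{proof}

\begin{proof}[Proof of Theorem~\ref{coh}]
We use induction on the Krull dimension of the coherent module $M$, for all frames at once. The minimal primes over $\Ann M$ are stable, and so is the torsion submodule of a module over a domain. Filtering $M$, we may assume that $R$ is a domain and $M$ is torsion-free. By Lemma~\ref{product} we may take $R$ standard. Filtering again, we may take $M$ generically simple.

After renumbering, repeated use of Lemmas~\ref{ss} and~\ref{split} embeds $M$ in $\Omega_1^{p_1}\otimes\cdots\otimes\Omega_h^{p_h}\otimes M'$, with $M'$ as at the start of this section. This module is filtered by modules $Z(q)$ with all $q_l\ge0$. We prove that $Z(q)$ is good by a second induction, on $\sum q_l$.

If some $q_l=0$, then $Z(q)$ lies in a coherent module over the frame with $R_l$ omitted, and the first induction applies. So let all $q_l\ge1$. The kernel of $d:L\to Z(q)$ is filtered by modules $Z(q')$ with smaller sum, so it is good.

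For a $\tau$-submodule $U\subseteq Z(q)$, let $L_U$ be the largest stable $R^\circ$-submodule of $L$ such that $(U+dL_U)/U$ is good. It exists since $L$ is noetherian over $R^\circ$. Torsion coherent $R^\circ$-modules are good by the first induction, so $L/L_U$ is torsion-free. By maximality, $L_U$ is the module $L_0$ which Lemma~\ref{key} attaches to $U+dL_U$. Hence $U\subseteq dL_U$, and $dL_U/U$ is good. Therefore the Poincar\'e series
$$P(U)=P(L_U)-P(L_U\cap\ker d)-P(dL_U/U)$$
is nice rational, the first term being the series of a finite $R^\circ$-module.

If $U_1\subseteq U_2\subseteq\cdots$, then the modules $L_{U_s}$ increase, and so are constant from some index $s$ on. From there on the chain lies between $U_s$ and $dL_{U_s}$. The quotient of these is good, so the chain stops.
\end{proof}

\section{Proof of the Main Theorem}\label{final}

It remains to relate trace rings to coherent modules. The first step adapts the method of Razmyslov and Zubrilin to the minors of the matrix $(\tau(ab))_{a,b\in A}$.

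\begin{lem}\label{minors}
Let $H$ be a commutative algebra on which $\g$ acts by derivations. Suppose it is generated by the values of an equivariant linear map $\tau:G_r\to H$ which kills $1$ and the odd elements. If all minors of size $\rho+1$ of $(\tau(ab))$ vanish, then $H\otimes G_r^{\otimes s}$ is good for every $s$.
\end{lem}
\begin{proof}
We use induction on $\rho$. Let $I$ be the ideal generated by the minors $\Delta(a;b)$ of size $\rho$, with $I=H$ if $\rho=0$. Both $H/I$ and $I/I^2$ are quotients of modules $H/I\otimes G_r^{\otimes s'}$, so the induction takes care of them. Also $I^2$ is a quotient of $\bar H\otimes G_r^{\otimes4\rho}$, where $\bar H=H/\Ann(I^2)$. So it is enough to treat $\bar H$, which acts faithfully on $\bar I=I/(I\cap\Ann I)$.

The vanishing of the larger minors gives the exchange relation
$$\Delta(a;b)\Delta(a';b')=\Delta(a';b)\Delta(a;b').$$
For $u\in A$, possibly with indeterminate coefficients, write $au=(a_1u,\ldots,a_\rho u)$. Then $\Delta(au;b)=\Delta(a;ub)$, and two exchanges give
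$$\Delta(au;b)\Delta(a';b')=\Delta(a;b)\Delta(a'u;b').$$
So $\Delta(a;b)\mapsto\Delta(au;b)$ is a well defined $H$-linear operator $\nu(u)$ on $\bar I$. Computing with rows and then with columns shows that $\nu(u)\nu(u')$ equals both $\nu(u'u)$ and $\nu(uu')$.

Thus $\bar H$ and the $\nu(u)$ generate a commutative algebra $R$, and $\nu$ is a multiplicative polynomial law of degree $\rho$. By Theorem~\ref{generic}(c) it gives a character $\chi$, where $\chi(u)$ is the linear term of $\nu(1+u)$. The algebra $\g$ acts on $R$ by commutators, and $\chi$ is equivariant.

Let $z$ be an indeterminate. Consider the vanishing minor with rows $a_0$, $a_1(1-zu),\ldots,a_\rho(1-zu)$ and columns $(1-zu)^{-1}b_0,b_1,\ldots,b_\rho$. Expanding along the first column shows that
$$\tau\big(a_0(1-zu)^{-1}b_0\big)\,\nu(1-zu)\,\Delta(a;b)$$
is a polynomial in $z$ of degree less than $\rho$. Its coefficient of $z^\rho$ gives $\tau(a_0\,p_u(u)\,b_0)=0$ in $R$. By Theorem~\ref{generic}(a), $\tau(A)$ lies in a finite $C_\rho$-module, and so $R$ is finitely generated.

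Give $R\otimes C_r^{\otimes s}$ the character obtained by adding $\chi$, the traces of the $s$ other factors, and the parity twists of all these. It becomes a frame. By the Cayley--Hamilton theorem $R\otimes\bar C_r^{\otimes s}$ is coherent over it. This module contains $\bar H\otimes G_r^{\otimes s}$ as a $\tau$-submodule, and Theorem~\ref{coh} applies.
\end{proof}

Now let $\Gamma$ be a trace T-ideal, and let $FX$ be the superspace with basis $X$. Using the sign rule for the action of $S_r$, put
$$\TR=\bigoplus_rV_r(\Gamma)\otimes_{S_r}(FX)^{\otimes r}.$$
This is the mixed supertrace ring of the generic elements $X$. Its pure part $TR$ is supercentral, and $\g$ acts on both. Their Poincar\'e series are $\bar P(\Gamma;n,m)$ and $P(\Gamma;n,m)$, where $n$ and $m$ count the even and odd variables. For a word $w$, let $\tau(w)=\tr(w)$ if $w$ is even and non-empty, and let $\tau(w)=0$ otherwise.

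\begin{lem}\label{goodTR}
Let $C\ge1$ and choose $e$ with $e!>12^{e+2}C^{2e+2}$. If $c_r(\Gamma)\le C^r$ for $r\le2e+2$, then $\TR$ is good.
\end{lem}
\begin{proof}
For a trace monomial $a$ and a non-empty word $b$, let $\langle a,b\rangle$ be the operator $f\mapsto a\tr(bf)$ on $\TR$. Let $\mathcal D$ be the algebra generated by the left multiplications by the $x\in X$ and by the $\langle1,x\rangle$. The operators $\langle a,b\rangle$ span an ideal $\mathcal D_1$ of $\mathcal D$. We claim that $\mathcal D$ is p.i.

Write $a$ as a pure trace monomial times a word. There are twelve types of $\langle a,b\rangle$, according to the parity of the pure trace monomial, the parity of $b$, and whether the word is empty, even or odd. Let $y_s=\langle a_s,b_s\rangle$ for $0\le s\le e+1$, and let $\sigma\in S_e$. Then $y_0y_{\sigma(1)}\cdots y_{\sigma(e)}y_{e+1}$ sends $f$ to
$$a_0\tr(b_0a_{\sigma(1)})\tr(b_{\sigma(1)}a_{\sigma(2)})\cdots\tr(b_{\sigma(e)}a_{e+1})\tr(b_{e+1}f).$$
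Fix the types of the $y_s$. Up to signs determined by $\sigma$ and the types, the part depending on $\sigma$ is a multilinear trace monomial in at most $2e+2$ words. So at most $C^{2e+2}$ linear conditions on the coefficients make a linear combination of these $e!$ products vanish. There are $12^{e+2}$ choices of types, so some non-trivial combination is an identity of $\mathcal D_1$. The same count shows that the image of $A$ in $\TR$ is p.i. Hence so is $\mathcal D/\mathcal D_1$, and the claim follows.

We apply Theorem~\ref{RKB} to $\mathcal D$ in three ways. First, the map $A\to\TR$ factors through some $G_r$, and so $\TR$ is a quotient of $TR\otimes G_r$.

Second, let $\mathfrak o$ be the ideal of $TR$ generated by the traces of odd words. If $w$ is odd, then $\tr(w)$ is supercentral with square zero, so $\langle\tr(w),b\rangle$ lies in the nilradical of $\mathcal D$. Applying long products of these operators to $1$ shows that $\mathfrak o$ is nilpotent.

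Third, the Capelli identity gives, for large $s$,
$$\sum_{\sigma\in S_s}\operatorname{sgn}(\sigma)\,\langle1,a_1\rangle b_{\sigma(1)}\cdots\langle1,a_s\rangle b_{\sigma(s)}=0\qquad(a_i\in A^+,\ b_i\in A).$$
Applying this to $1$ shows that $\det(\tau(a_ib_l))=0$ in the commutative algebra $H=TR/\mathfrak o$. Only the row $a=1$ is missing, so all minors of size $s+1$ vanish.

Thus $TR\otimes G_r$ has a finite filtration, by powers of $\mathfrak o$, whose layers are quotients of modules $H\otimes G_r^{\otimes s'}$. These are good by Lemma~\ref{minors}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Both $\TR$ and $TR$ are $\tau$-submodules of $\TR$. So Lemma~\ref{goodTR} gives (a) for $n\ge3$ and $m\ge2$. The other cases follow by setting variables equal to zero.

For (b) we first confine the cocharacter to a hook, as Amitsur and Regev did for ordinary identities \cite{AR}. By the hook formula we can choose $k\ge3$ so that the irreducible representation of square shape $(k^k)$ has dimension greater than $C^{2k^2+1}$. Its central idempotent $\epsilon\in FS_{k^2}$ then kills $V_r(\Gamma)$ for $k^2\le r\le2k^2+1$. Let $\Gamma_0$ be the trace T-ideal generated by the multilinear elements of $\Gamma$ of degree at most $\max\{2k^2+1,2e+2\}$. It is finitely generated.

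Let $w$ be any multilinear trace monomial of degree at least $k^2$. Delete the traces which involve none of $x_1,\ldots,x_{k^2}$, and replace each maximal run of other variables by a single variable. The result has degree at most $2k^2+1$, and so $\epsilon w\in\Gamma_0$. Hence no partition occurring in any $V_r(\Gamma_0)$ contains $(k^k)$.

Take $X$ with $k$ even and $k$ odd variables, and form $\TR$ for $\Gamma_0$. It is good by Lemma~\ref{goodTR}. Each trace T-ideal containing $\Gamma_0$ defines a $\tau$-submodule of it. T-ideals are determined by their multilinear elements, so by Theorem~\ref{hook} this correspondence preserves strict inclusions. Therefore the trace T-ideals containing $\Gamma_0$ satisfy the ascending chain condition, and $\Gamma$ is finitely generated.
\end{proof}

\section{Examples}\label{examples}

Give $F^r$ the trace $\tr(a_1,\ldots,a_r)=\sum\alpha_ia_i$. Its pure trace ring in $n$ variables is generated by the deformed power sums $\sum_i\alpha_iw(z_i)$, where $z_i\in F^n$ and $w$ runs over the monomials. When some of the weights add up to zero, this ring need not be finitely generated, see \cite{SV}. By Theorem~\ref{main} its Poincar\'e series is nice rational for all weights. The same holds for any weighted sum of traces and supertraces on a product of algebras $M_{k_i,\ell_i}$.

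The next example shows why exact forms had to appear in the proof. Take the dual numbers, with $\tr(a+b\epsilon)=b$. Writing the generic elements as $z_i+\epsilon\,dz_i$, we get $\tr(f)=df$. So the pure trace ring is the subalgebra of the commutative polynomial ring $F[z,dz]$ generated by the exact forms. In degree zero in the $dz_i$ it is $F$, and in degree one it is the space of exact forms. In higher degrees it is everything, because
$$2f\,dz_i\,dz_l=d(fz_i)\,dz_l+d(fz_l)\,dz_i-df\,d(z_iz_l).$$
Adding these up,
$$P(\Gamma;n,0)=\frac1{\prod(1-t_i)^2}-\frac{t_1+\cdots+t_n}{\prod(1-t_i)}.$$

Finally, let $\Gamma$ be generated by $xy-yx$ alone. Its trace codimensions are Bell numbers, which are not exponentially bounded, and
$$P(\Gamma;1,0)=\prod_{i\ge1}(1-t^i)^{-1}$$
is not rational. So in Theorem~\ref{main}(a) it is not enough to assume a polynomial identity. We do not know whether (b) holds without the growth hypothesis.

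\end{document}
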